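# An inverse theorem for pairwise-connected distributions of every arity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a bounded function with noticeable $k$-wise correlation under a pairwise-connected distribution correlates with a low-degree function times a nilsequence of degree $k-2$. This answers, in qualitative form, the general inverse question of the Bhangale–Khot–Liu–Minzer program. For distributions with no Abelian embedding we also replace their tower-type bounds by polynomial ones.

## 1. Introduction

Let $k\ge2$, and let $\mu$ be a distribution on $\Sigma_1\times\dots\times\Sigma_k$ whose marginals $\mu_l$ have full support and whose atoms have probability at least $\alpha$. For 1-bounded $f_l:\Sigma_l^n\to\mathbb C$, put
$$\operatorname{Cor}_\mu=\mathbb E_{(z_1,\dots,z_k)\sim\mu^{\otimes n}}\,f_1(z_1)\cdots f_k(z_k).$$

An *Abelian embedding* is a family of maps $\sigma_l$ from $\Sigma_l$ to an Abelian group, not all constant, with $\sum_l\sigma_l(a_l)=0$ on the support of $\mu$. We call $\mu$ *pairwise connected* if the support of every two-coordinate marginal is a connected bipartite graph. Without this condition, arbitrary functions of the string of components can correlate. Distributions with no Abelian embedding are pairwise connected [4].

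A function from $\Sigma^n$ to an Abelian group has *degree at most $d$* if it is a sum of functions of at most $d$ coordinates each.

**Previous results.** Suppose $|\operatorname{Cor}_\mu|\ge\varepsilon$.

- If $\mu$ has no Abelian embedding, then $f_1$ correlates with a low-degree function. Mossel [12] proved this for connected $\mu$, Bhangale, Khot and Minzer [1] for $k=3$, and Bhangale, Khot, Liu and Minzer [4] for all $k$. The bound in [4] is a tower of $k^{O(k)}$ exponentials in $1/\varepsilon$.
- If $k=3$ and $\mu$ is pairwise connected, then $f_1$ correlates with a low-degree function times a product function [2, 3]. This extends to larger $k$ when the marginal on $k-1$ coordinates has no Abelian embedding [4].

The general pairwise-connected problem is posed in [4] and in Minzer's survey [11, Question 2.6]. It includes the inverse problem for Gowers norms over finite fields. To my knowledge it was open for every $k\ge4$.

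**New results.** A *nilmanifold of degree $d$* is a quotient $G/\Gamma$ of the following kind. The Lie group $G$, possibly disconnected, has closed subgroups $G=G_0=G_1\ge\dots\ge G_{d+1}=1$ with $[G_i,G_j]\le G_{i+j}$. The subgroup $\Gamma$ is discrete, and $\Gamma\cap G_i$ is cocompact in $G_i$. A *polynomial map* $\Sigma^n\to G/\Gamma$ has the form
$$P(x)=\Big(\prod_{S\subseteq[n],\,|S|\le d}g_S(x_S)\Big)\Gamma,\qquad g_S:\Sigma^S\to G_{|S|},\tag{1}$$
with the sets ordered by size and then lexicographically. For continuous $F$, the function $F\circ P$ is a *nilsequence*.

**Theorem 1.** *For all $k,\alpha,\varepsilon$ there are $\delta>0$, $D\in\mathbb N$ and a finite list of pairs $(G/\Gamma,F)$, each a nilmanifold of degree $k-2$ with a continuous 1-bounded function, such that the following holds for every $n$. If $\mu$ is pairwise connected and $|\operatorname{Cor}_\mu|\ge\varepsilon$, then*
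$$|\langle f_1,\;L\cdot(F\circ P)\rangle|\ge\delta\tag{2}$$
*for some pair on the list, some polynomial map $P:\Sigma_1^n\to G/\Gamma$, and some $L$ of degree at most $D$ with $\|L\|_2\le1$.*

For $k=3$, Fourier expansion of $F$ gives the product functions of [3]. Section 8 shows that every function in (2) is a genuine obstruction for some pairwise-connected distribution, and that the degree $k-2$ is optimal. The proof uses compactness and gives no explicit bounds.

Let $T_t$ be the noise operator that resamples each coordinate with probability $t$.

**Theorem 2.** *If $\mu$ has no Abelian embedding, then $|\operatorname{Cor}_\mu|\le\langle f_1,T_tf_1\rangle^{c}$, where $c,t>0$ depend only on $k,\alpha$.*

Since $\langle f,T_tf\rangle\le\|f^{\le D}\|_2^2+(1-t)^D$, the main theorem of [4] therefore holds with degree $O(\log(2/\varepsilon))$ and correlation $\varepsilon^{O(1)}/2$.

**Standard tools.** Throughout, $(\Sigma,\pi)$ has atoms of probability at least $\alpha$.

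- **(T1)** If $M$ is a positive semidefinite Markov operator on $L^2(\pi)$ with spectral gap at least $t$, then $M^{\otimes n}\preceq T_t$.
- **(T2)** By hypercontractivity [13], real $u$ of degree at most $d$ satisfy $\mathbb Eu^4=O_{d,\alpha}((\mathbb Eu^2)^2)$. Also, if $y$ is obtained from $x\sim\pi^n$ by resampling coordinates independently, each with probability at least $t$, then $\Pr[x,y\in Z]\le\Pr[Z]^{1+\kappa}$ for some $\kappa=\kappa(t,\alpha)\in(0,1]$.
- **(T3)** Let $(\xi_i,\zeta_i)_{i\le n}$ be i.i.d., where $\xi_i$ has a fixed finitely supported law and $\zeta_i$ takes one value with probability $1-s$. Then 1-bounded functions of $\xi$ and of $\zeta$ have covariance $O(\sqrt s)$, uniformly in $n$. This is because maximal correlation tensorizes [14].

## 2. Proof of Theorem 2

A *system* is a distribution on tuples whose coordinates are called *ports*. One port is the *root*, and each port carries a 1-bounded function. We start with $\mu$, rooted at port 1.

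To *glue* along a set $V$ of non-root ports, take two copies of the system that agree on $V$ and are conditionally independent given $V$, and then delete $V$. Keep the first root as the root, and conjugate the functions in the second copy. By Cauchy–Schwarz, the new correlation is at least the squared modulus of the old one. Every port's marginal is still one of the $\mu_l$.

Fix $a\in\Sigma_1$. We will reach a system with this property:

$(*)$ For each $b\neq a$, two support tuples with root values $a$ and $b$ agree at all other ports.

This suffices. The Markov operator $M$ that goes from the root to the other ports and back is then irreducible. The final correlation is at most $\langle f_1,M^{\otimes n}f_1\rangle^{1/2}$, so (T1) applies. The constants are uniform because there are finitely many possible supports, and gluing at worst squares the smallest atom.

**Step 1: fixing the root.** Call a relation *rigid* if it uses every letter at every port and has no Abelian embedding.

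Suppose we attach a rigid relation $R$, through one port, to a port $p$ of another relation that uses every letter at $p$, and then delete $p$. Every Abelian embedding of the result is constant on each remaining port of $R$. Indeed, its sum over those ports is determined by the letter at $p$, which would otherwise give an embedding of $R$. In particular, gluing along one port preserves rigidity.

In a *round*, list the current non-root ports and glue along each in turn. This attaches a rigid system to every listed port.

Let $S_p$ be the set of letters occurring at $p$ when the root equals $a$. If $p'$ belongs to the system attached at $p$, then $S_{p'}$ is the neighbourhood of $S_p$ in a connected bipartite graph, which is the support of a coupling of the two marginals. So $S_{p'}$ has larger measure than $S_p$, unless both are full.

After finitely many rounds all the sets $S_p$ are therefore full. After one more round, the relation $R_a$ obtained by fixing the root to $a$ and deleting it is rigid.

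**Step 2: an identity in free groups.** Fix $u\in R_a$. In the free group on the alphabet of port $p$, let $F_p$ be generated by the elements $cu_p^{-1}$, where $c$ ranges over letters. Let $H\le\prod_pF_p$ be generated by $eu^{-1}$ for $e\in R_a$. We claim $H=\prod_pF_p$.

This is clear for one port, so suppose there are $m\ge2$. Pairwise connectivity shows that $H$ surjects onto each $F_p\times F_{p'}$. We now use a commutator argument familiar from the work of Bridson, Howie, Miller and Short. For each $p'\ne p$, choose an element of $H$ that is trivial at $p'$ and arbitrary at $p$. Their iterated commutator is trivial outside $p$. Thus $H$ contains the $(m-1)$st term of the lower central series of $\prod_pF_p$.

Since $R_a$ has no Abelian embedding, $H$ surjects onto the abelianization. A subgroup of a nilpotent group with this property is the whole group, which proves the claim.

For each $b\ne a$, choose a tuple $w$ with root value $b$, and apply the claim to the non-root part of $wu^{-1}$. Concatenating the resulting identities gives support tuples $e_1,\dots,e_N$, divided into one segment of even length for each $b$, such that:

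1. At every non-root port, each segment of $e_1e_2^{-1}e_3\cdots e_N^{-1}$ is trivial in the free group.
2. The root value is always $a$, except in the last tuple of the segment for $b$, where it is $b$.

**Step 3: simplifying the cancellation.** We adapt the method by which Braverman and Minzer [5] turn such identities into Cauchy–Schwarz proofs for XOR games.

Read each non-root port's word from left to right using a stack. Record $0$ when the new letter cancels the top of the stack, and $1$ when it is pushed. Let $z$ be the lexicographically largest record, and let $V$ be the set of ports with that record. If $z=1010\cdots$, the smallest possible record, then the last two tuples of each segment give $(*)$.

Otherwise put $r(j)=j$ if $z_j=1$, and let $r(j)$ be the position cancelled by $j$ if $z_j=0$. Glue along $V$ and replace $e_j$ by the support tuple $(e_j,e_{r(j)})$. Every word in the second copy can be cancelled according to $z$, so properties 1 and 2 persist.

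We check that all new records are smaller than $z$. The ends of segments are not in the image of $r$, so the copy of the root reads $aa^{-1}aa^{-1}\cdots$. Now let $p\notin V$ be a non-root port whose record first differs from $z$ at $j$. As long as the record of its copy agrees with $z$, the copy cancels whenever $z$ does. If they agree before $j$, the top stack position $i$ satisfies $r(i)=i$, and also $r(j)=j$. The copy then cancels at $j$, as $p$ does.

The largest record has decreased, so the process terminates. ∎

## 3. Random cubes and nilspaces

A *random $m$-cube with rates* $\mathbf t=(t_1,\dots,t_m)$ is sampled as follows. Independently put each coordinate into at most one of the blocks $I_1,\dots,I_m$, choosing $I_j$ with probability $t_j$. Sample independent $x,y\sim\pi^n$. For $v\subseteq[m]$, let $x^v$ equal $y$ on $I_v=\bigcup_{j\in v}I_j$ and $x$ elsewhere. With $\mathcal C$ denoting conjugation, put
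$$\square_{\mathbf t}(f)=\mathbb E\prod_v\mathcal C^{|v|}f(x^v).$$
Write $\square_t^m$ when all rates equal $t$. This is a higher-order version of the swap norm of [3].

For fixed blocks, this box average is the mean squared modulus of an average over the coordinates of any one block. By Jensen's inequality it is *monotone*: removing coordinates from a block can only increase it.

**Lemma 3.** *If $\mu$ is pairwise connected, then $|\operatorname{Cor}_\mu|^{2^{k-1}}\le\square_t^{k-1}(f_1)$ for some $t=t(k,\alpha)>0$.*

*Proof.* Partition $[n]$ uniformly at random into $J_2,\dots,J_k$, and condition on $z_l|_{J_l}$ for every $l\ge2$. The $k-1$ groups of columns remain independent, and $f_l(z_l)$ does not depend on group $l$.

The Gowers–Cauchy–Schwarz inequality bounds the left side by a box average of $f_1$. In it, the two letters at a coordinate in $J_l$ form one step of the chain $M_l:\Sigma_1\to\Sigma_l\to\Sigma_1$. This chain has spectral gap at least some $t_0(\alpha)>0$.

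With everything outside $J_l$ fixed, the average has the form $\langle U,M_l^{\otimes J_l}U\rangle$. By (T1), replacing $M_l$ by $T_{t_0}$ can only increase it. Do this for each $l$, and take $t=t_0/(k-1)$. ∎

Theorem 1 now follows from the next statement.

**Theorem 4.** *If $f:\Sigma^n\to\mathbb C$ is 1-bounded and $\square_t^{d+1}(f)\ge\varepsilon$, then $f$ satisfies (2) with a nilmanifold of degree $d$. The list, $\delta$ and $D$ depend only on $d,\alpha,t,\varepsilon$.*

We use four external results about nilspaces. A compact $d$-step nilspace is a compact metric space $X$ with closed sets of *cubes* $\mathrm{Cu}^m(X)\subseteq X^{\{0,1\}^m}$. Cubes are preserved by precomposition with maps whose coordinates have the form $0$, $1$, $v_j$ or $1-v_j$. Each vertex of a $(d+1)$-cube is determined by the others. All further structure that we need is listed here.

**(N1)** [6, 7] There are nilspace factors $X=X_d\to\dots\to X_0=\{\mathrm{pt}\}$, surjective on cubes. The fibres of $X_j\to X_{j-1}$ are the orbits of a free continuous action of a compact Abelian group $A_j$. If $c$ is a cube of $X_j$ and $a:\{0,1\}^m\to A_j$, then $c+a$ is a cube exactly when $a$ has degree at most $j$. If all the $A_j$ are Lie groups, $X$ has *finite rank*.

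**(N2)** [6, 7] Every compact $d$-step nilspace is an inverse limit of finite-rank ones. These are closed under products, and there are countably many up to isomorphism.

**(N3)** [8, Theorem 4.2] Let $(W_v)$, indexed by finite $v\subset\mathbb N$, be random elements of a compact metric space $K$. Their law is a *cubic coupling* if the following hold.

- (a) For finite $v_0$ and disjoint nonempty finite $B_1,\dots,B_m$, the law of $(W_{v_0\triangle\bigcup_{j\in v}B_j})_{v\subseteq[m]}$ depends only on $m$.
- (b) $W_\emptyset$ and $W_{\{1\}}$ are independent.
- (c) In every finite cube, two adjacent faces of codimension one are conditionally independent given their intersection.

For a cubic coupling and any $d$, there are a compact $d$-step nilspace $X$ and a Borel map $\gamma:K\to X$ such that $(\gamma(W_v))_{v\subseteq[d+1]}$ is almost surely a cube. Moreover, for bounded $U_v$, we have $\mathbb E\prod_{v\subseteq[d+1]}U_v(W_v)=0$ whenever some $\mathbb E[U_v\mid\gamma]=0$.

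**(N4)** [9] Every finite-rank $d$-step nilspace is the image of a nilmanifold of degree $d$ under a continuous morphism that is surjective on cubes.

Call $P:\Sigma^n\to X$ *polynomial* if $P=c\circ\iota$, where $c$ is a cube and $\iota:\Sigma^n\to\{0,1\}^{[n]\times\Sigma}$ is the indicator encoding. Then $(P(x^v))_v$ is always a cube. Polynomial maps lift through the maps in (N1) and (N4). A polynomial map to $X_j$ remains polynomial after adding an $A_j$-valued function of degree at most $j$. On a nilmanifold, the standard factorization of Host–Kra cubes gives the form (1). It thus suffices to prove Theorem 4 with finite-rank nilspaces in place of nilmanifolds.

Sections 4–6 turn maps that approximately preserve random cubes into global polynomial maps. Section 7 constructs such maps.

## 4. Three finite lemmas

Let $A$ be a closed subgroup of $\mathbb T=\mathbb R/\mathbb Z$, and let $\|\cdot\|$ denote distance to $0$. Constants may depend on $A,d,\alpha$. Put
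$$\partial_m\psi=\sum_{v\subseteq[m]}(-1)^{|v|}\psi(x^v).$$

Given letters $a_1,\dots,a_r$, let $R_T$ substitute $x_i=a_i$ for $i\in T$. Then
$$\psi-\sum_{\emptyset\ne T\subseteq[r]}(-1)^{|T|+1}R_T\psi=\prod_{i\le r}(1-R_{\{i\}})\psi.\tag{3}$$
The right side vanishes wherever some $x_i=a_i$. It vanishes everywhere if $\psi$ has degree less than $r$.

The first lemma is a metric low-degree test. Its proof follows the pattern of the Reed–Muller analysis of Bhattacharyya, Kopparty, Schoenebeck, Sudan and Zuckerman.

**Lemma 5.** *For $\psi:\Sigma^n\to A$, let $\Delta$ be the minimum of $\mathbb E\|\psi-Q\|^2$ over $A$-valued $Q$ of degree at most $d$. Then $\Delta=O(\mathbb E\|\partial_{d+1}\psi\|^2)$, where all rates are $1/(d+1)$.*

*Proof.* Put $\rho(\psi)=1-\square^{d+1}_{1/(d+1)}(e^{2\pi i\psi})$, so that $\rho\asymp\mathbb E\|\partial_{d+1}\psi\|^2$.

We first show that $\Delta=O(\rho)$ when $\Delta\le\delta_0$, for a small constant $\delta_0$. We may assume that the minimizer is $Q=0$.

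Suppose $A=\mathbb T$, and lift $\psi$ to $u$ with $|u|\le1/2$. By minimality, $u$ is orthogonal to real functions of degree at most $d$. Its Efron–Stein decomposition gives
$$\mathbb E(\partial_{d+1}u)^2=2^{d+1}\sum_S\Pr[S\text{ meets every block}]\,\|u_S\|_2^2=\Omega(\Delta).$$
The set $Z=\{|u|>2^{-d-3}\}$ has measure $O(\Delta)$. By (T2), it contains two vertices with probability $O(\Delta^{1+\kappa})$. Outside that event, $|\partial_{d+1}u|\le3/4$, so $\|\partial_{d+1}\psi\|\ge|\partial_{d+1}u|/3$. Hence $\rho\ge\Omega(\Delta)-O(\Delta^{1+\kappa})$. For finite $A$, the same bound follows from the event that $\psi$ is nonzero at exactly one vertex.

It remains to show that $\rho\le\eta$ implies $\Delta\le\delta_0$, for a small constant $\eta$. Choose $r$ with $(1-\alpha)^r\le\delta_0$, and induct on $n$.

If $n\le r$, every $(d+1)$-fold difference in distinct coordinates is $O_r(\sqrt\eta)$. So are all coefficients of degree above $d$ in the expansion (4) below, and we delete them.

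If $n>r$, monotonicity gives letters $a_i$, for $i\le r$, with $\rho(\psi|_{x_i=a_i})\le\eta$. By induction and the first part, these restrictions have approximations $Q_i$ with mean squared error $O(\eta)$. By (3), the function $Q=\sum_{T\ne\emptyset}(-1)^{|T|+1}R_TQ_{\min T}$ satisfies
$$\mathbb E\|\psi-Q\|^2\le\delta_0/4+O_r(\eta)\le\delta_0.\qquad∎$$

Fix a letter $0\in\Sigma$. Every function has a unique expansion
$$Q(x)=\sum_S\ \sum_{a\in(\Sigma\setminus0)^S}q_{S,a}\,1[x_S=a].\tag{4}$$
For $Q$ of degree at most $d$, its *top array* has entry $(q_{S,a})_a$ at each $d$-set $S$. Restricting coordinates outside $S$ does not change this entry.

**Lemma 6.** *There is $\eta_1>0$ such that every $Q:\Sigma^n\to\mathbb T$ of degree at most $d$ with $\mathbb E\|Q\|^2\le\eta_1$ satisfies $\sum_{|S|=d,\,a}\|q_{S,a}\|^2\le1$.*

*Proof.* We show by induction on $n$ that $Q$ has a real lift $u$ of degree at most $d$ with $\mathbb Eu^2\le2\eta_1$. For $n\le d$, take the smallest lift.

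Otherwise choose $a_i$, for $i\le d+1$, with $\mathbb E[\|Q\|^2\mid x_i=a_i]\le\eta_1$, and take lifts $u_i$ of these restrictions. By (3), $u=\sum_{T\neq\emptyset}(-1)^{|T|+1}R_Tu_{\min T}$ lifts $Q$, and $\mathbb Eu^2=O(\eta_1)$. Since $u^2\le\|Q\|^2+4u^4$, (T2) improves this to $\eta_1+O(\eta_1^2)\le2\eta_1$.

Finally, each top coefficient of $u$ at $S$ is $O(\|u_S\|_2)$. Summing squares proves the lemma. ∎

A *subcube* $C=(I,x)$ consists of the points agreeing with $x$ outside $I$. A *$t$-random* set contains each coordinate independently with probability $t$.

Consider arrays indexed by $d$-sets, with entries in a compact subset of Euclidean space. For top arrays, embed $\mathbb T$ as a circle of circumference 1. Write $|a-b|_J^2=\sum_{S\subseteq J}|a_S-b_S|^2$. Say that $a,b$ are *$\lambda$-close on $I$* if $|a-b|_{I\setminus V}\le\lambda$ for some $V$ with $|V|\le\lambda$.

The next lemma is an agreement test, related to those of [2] and [10].

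**Lemma 7.** *Let $d\ge1$, and let $I,I'$ be independent $t$-random sets. Suppose each subcube $C=(I,x)$ carries an array $a_C$ on $I$, and let $\mathcal G$ be a family of subcubes. Call the pair $(I,x)$ coherent if its subcube is in $\mathcal G$ and*
$$\Pr_{I'}\big[\,|a_{I,x}-a_{I',x}|_{I\cap I'}\le1\,\big]\ge0.9.$$
*If $\Pr[(I,x)\text{ is coherent}]\ge c$, then some array $a$ on $[n]$ satisfies*
$$\Pr[\,C\in\mathcal G\text{ and }a_C\text{ is }\lambda\text{-close to }a\text{ on }I\,]\ge1/\lambda,$$
*where $\lambda=\lambda(c,t,d,\alpha)$.*

*Proof.* Below, "close" and all constants depend only on these parameters.

For any event $\mathcal E$ about a $t$-random set $I$ and any $\gamma>0$, there is $V$ with $|V|\le d/(t^d\gamma^2)$ such that
$$\Pr[\mathcal E\mid S\subseteq I]\ge\Pr[\mathcal E]-\gamma\quad\text{for all $d$-sets $S$ disjoint from }V.\tag{5}$$
To see this, let $V$ be the union of a maximal disjoint family of violating sets, and apply Bessel's inequality to the orthogonal functions $1[S\subseteq I]-t^d$.

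*One array for each point.* Let $a^x_S$ be the centre of a smallest closed ball in the entry space that contains $(a_{I',x})_S$ with probability at least $0.6$, given $S\subseteq I'$.

Fix a coherent $(I,x)$, and apply (5) with $\gamma=0.1$ to its agreement event $\mathcal E$. For $S\subseteq I\setminus V$, put
$$r_S^2=5\,\mathbb E\big[1_{\mathcal E}\,|(a_{I,x}-a_{I',x})_S|^2\mid S\subseteq I'\big].$$
By Markov's inequality, the ball of radius $r_S$ about $(a_{I,x})_S$ has conditional probability at least $0.6$. It meets the smallest such ball, so $|(a^x-a_{I,x})_S|\le2r_S$. Also $\sum_Sr_S^2\le5t^{-d}$. Thus $a^x$ and $a_{I,x}$ are close on $I$.

*Nearby points.* Let $B$ be the set of $x$ that are coherent with probability at least $c/2$ over $I$. Take independent points $x,y$ of a random subcube. With probability at least $c^2/4$, both lie in $B$ and are coherent with $I$, so $a^x$ and $a^y$ are close on $I$.

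Keep each element of $I$ with probability $1/2$ to form $J$. This avoids the exceptional coordinates with constant probability, so
$$\Pr[x,y\in B,\ |a^x-a^y|_J\le\lambda_1]\ge c_1.$$
Given $J$, the pair $(x,y)$ satisfies (T2) with rate $t/2$.

*Independent points.* Partition $B$ according to the value of
$$\big(\lfloor\langle g_l,a^x|_J\rangle/(2m\lambda_1)+U_l\rfloor\big)_{l\le m},$$
where the $g_l$ are independent standard Gaussian vectors and the $U_l$ are independent and uniform in $[0,1]$. Vectors within distance $\lambda_1$ get the same value with probability at least $1/2$. Vectors at distance above $4m\lambda_1$ do so with probability at most $2^{-m}$.

If the cells have measures $p_Z$, then (T2) and Jensen's inequality give
$$c_1/2\le\mathbb E\sum_Zp_Z^{1+\kappa}\le\Big(\mathbb E\sum_Zp_Z^2\Big)^\kappa.$$
Take $m$ to be a large constant. For independent $x,x'$, we then have $x\in B$ and $|a^x-a^{x'}|_J\le4m\lambda_1$ with probability at least some $c_2>0$. Fix $x'$ achieving this, and put $a=a^{x'}$.

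For a set of $x\in B$ of measure at least $c_2/2$, the event $\mathcal E=\{|a^x-a|_J\le4m\lambda_1\}$ has probability at least $c_2/2$ over $J$. Expanding $\mathbb E[1_{\mathcal E}|a^x-a|_J^2]$ and applying (5) with $\gamma=c_2/4$ shows that $a^x$ and $a$ are close on $[n]$. For each such $x$ and each coherent $I$, the array $a_{I,x}$ is therefore close to $a$. ∎

## 5. The limit space

Fix a sequence of spaces $(\Sigma^{n_j},\pi_j^{n_j})$ and a nonprincipal ultrafilter. Let $\Omega$ be the ultraproduct, with its Loeb measure. Every measurable map from $\Omega$ to a compact metric space is almost everywhere an ultralimit of maps, and we choose such representatives.

Averages over cubes and subcubes are ultralimits of the finite averages. A polynomial map on $\Omega$ means a sequence of polynomial maps with a fixed target and degree.

The operators $T_t$ on $L^2(\Omega)$ are positive semidefinite, increase as $t\downarrow0$, and satisfy $T_sT_t=T_{s+t-st}$. Their strong limit is a self-adjoint idempotent Markov operator. It is therefore the conditional expectation onto a σ-algebra $\mathcal S$, whose sets and functions we call *stable*. A function $u$ is orthogonal to $L^2(\mathcal S)$ exactly when $\langle u,T_tu\rangle=0$ for all $t>0$.

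**Lemma 8.** *For bounded $f_v$ on $\Omega$, the average $\mathbb E\prod_{v\subseteq[m]}f_v(x^v)$ converges as the positive rates $t_1,\dots,t_m$ tend jointly to $0$.*

*Proof.* We may take the $f_v$ real. For signs $(z_u)_{u\in\{0,1\}^m}$, put $F_z(x,u)=z_uf_u(x)$. Let $B_z(\mathbf t)$ be its box average when a uniform bit $u_j$ is adjoined to block $j$. This is bounded and monotone in every rate, so it converges.

Multiply $B_z$ by $\prod_uz_u$ and average over $z$. The only surviving terms are those in which the two samples of each bit differ. By the reflection symmetry of the cube, their total is $2^{-m}$ times the required average. ∎

Let $H$ be a continuous function of $(\phi(x^v))_v$, where $\phi$ is a measurable map to a compact metric space. By Lemma 8 and Stone–Weierstrass, the limit $\Lambda[H]=\lim_{\mathbf t\to0}\mathbb EH$ exists. Define the *local mean* $\mathsf M[H]$ to be the stable function satisfying
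$$\mathbb E[w\,\mathsf M[H]]=\Lambda[w(x)H]\quad\text{for all bounded stable }w.$$
It is linear and monotone in $H$. Directly from the definitions,
$$\mathsf M[h(x^v)]=\mathbb E[h|\mathcal S],\qquad \mathsf M[h(x)h'(x^{\{1\}})]=\mathbb E[h|\mathcal S]\,\mathbb E[h'|\mathcal S],\tag{6}$$
$$\|h-\mathbb E[h|\mathcal S]\|_1\le\Lambda\big[|h(x)-h(x^{\{1\}})|\big].\tag{7}$$

## 6. From approximate to global polynomials

In this section $B$ and $B'$ denote stable sets of positive measure.

**Proposition 9.** *Let $\eta>0$ be sufficiently small in terms of $A,d,\alpha$. Suppose $\psi:\Omega\to A$ satisfies $\mathsf M[\|\partial_{d+1}\psi\|^2]\le\eta$ on $B$. Then there are an $A$-valued $Q$ of degree at most $d$ and $B'\subseteq B$ such that $\mathbb E[\|\psi-Q\|^2\mid\mathcal S]=O(\eta)$ on $B'$. The constant does not depend on $B$.*

*Proof.* Suppose $d=0$. By (6), on $B$, two independent samples from the conditional law of $\psi$ given $\mathcal S$ have mean squared distance at most $\eta$. Some constant in a countable dense subset of $A$ therefore works on a set of positive measure.

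For $d\ge1$, it suffices by induction to find $Q$ and $B'$ with $\mathsf M[\|\partial_d(\psi-Q)\|^2]=O(\eta)$ on $B'$.

Put $\beta=\Pr[B]$. Let $C=(I,x)$ be a subcube with $t$-random $I$, and let $b_C$ be the density of $B$ in $C$. Fix $t$ so small that
$$\mathbb E|1_B(x)-b_C|<\eta\beta,\qquad\mathbb E\big[1_B(x)\|\partial_{d+1}\psi\|^2\big]<2\eta\beta,$$
where the cube has rates $t/(d+1)$. We work at the finite indices where these inequalities hold.

Let $Q_C$ be a best approximation of degree at most $d$ to $\psi$ on $C$. Let $\Delta_C$ be its mean squared error and $a_C$ its top array. Lemma 5 gives $\mathbb E[b_C\Delta_C]=O(\eta\beta)$.

Given $C$, the mean squared error of $Q_C$ on the random smaller subcube $(I\cap I',x)$ has expectation $\Delta_C$. Hence, conditional on $x\in B$, this error, $\Delta_C$ and $1-b_C$ all have expectation $O(\eta)$. The same holds with $I$ and $I'$ exchanged. Lemma 6, applied to $Q_{I,x}-Q_{I',x}$ on the smaller subcube, gives
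$$\Pr\big[|a_{I,x}-a_{I',x}|_{I\cap I'}\le1\mid x\in B\big]=1-O(\eta).$$

Let $\mathcal G$ consist of the subcubes with $b_C\ge1/2$ and $\Delta_C\le C_0\eta$, for a large constant $C_0$. Lemma 7 applies with $c=\beta/2$. It gives a polynomial $Q$ and a family $\mathcal G'\subseteq\mathcal G$, of probability at least $1/\lambda$, on which the top arrays of $Q$ and $Q_C$ are $\lambda$-close. Here $\lambda$ is independent of the finite index.

Choose $d$ blocks inside $I$, each with conditional rate $s/t$. Fix $C\in\mathcal G'$. With probability $1-O(\lambda s/t)$, the blocks avoid its exceptional coordinates. If $q_{S,a}$ are the top coefficients of $Q_C-Q$, then
$$\partial_d(Q_C-Q)=\sum_{S}\sum_aq_{S,a}\prod_{i\in S}\big(1[x_i=a_i]-1[y_i=a_i]\big),$$
where $S$ ranges over the $d$-sets meeting every block. Lift the coefficients to $[-1/2,1/2]$. Terms with different $S$ are then orthogonal, so
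$$\mathbb E\|\partial_d(Q_C-Q)\|^2=O\big(\lambda s/t+\lambda^2(s/t)^d\big).$$
Also $\mathbb E\|\partial_d(\psi-Q_C)\|^2=O(\eta)$.

Put $w(x)=\Pr_I[(I,x)\in\mathcal G']$. This function is stable, because $|\mathbb E[wu]|\le\langle u,T_tu\rangle^{1/2}$ for every $u$. Let $s\to0$, using (T3) for fixed $x$ to decouple $I$ from the blocks. We obtain
$$\mathbb E\big[w\,\mathsf M[\|\partial_d(\psi-Q)\|^2]\big]=O(\eta)\,\mathbb Ew.$$
Since $\mathbb E[w1_B]=\mathbb E[1_{\mathcal G'}b_C]\ge\frac12\mathbb Ew>0$, the required $B'$ exists. ∎

For a finite-rank nilspace $X$ of step at most $d$, let $\operatorname{def}(c)$ be the distance from a configuration $c$ to $\mathrm{Cu}^{d+1}(X)$. Write $\operatorname{def}\phi$ for $\operatorname{def}((\phi(x^v))_v)$.

**Proposition 10.** *For every such $X$ and $\varepsilon>0$ there is $\eta>0$ with the following property. If $\phi:\Omega\to X$ satisfies $\mathsf M[\operatorname{def}\phi]\le\eta$ on $B$, then there are a polynomial map $P$ and $B'\subseteq B$ with $\mathbb E[\operatorname{dist}(\phi,P)\mid\mathcal S]\le\varepsilon$ on $B'$.*

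*Proof.* We repeatedly use a compactness fact. If $H,H'\ge0$ are continuous on a compact space and $H'$ vanishes wherever $H$ does, then for each $\gamma>0$ there is $C_\gamma$ with $H'\le\gamma+C_\gamma H$. So smallness of local means passes from $H$ to $H'$. Here "small" means arbitrarily small once $\eta$ is small enough, uniformly in $\phi$ and $B$.

Induct on the step $j$, the case $j=0$ being trivial. The projection of $\phi$ to $X_{j-1}$ has small defect in local mean. After shrinking $B$, it is close in local mean to a polynomial map. Lift that map to a polynomial map $P_0$ into $X$.

Choose $\psi(x)\in A_j$ minimizing $\operatorname{dist}(\phi(x),P_0(x)+\psi(x))$. This distance has small local mean on $B$.

If $c'$ and $c'+a$ are cubes, then (N1) says that the alternating sum of $a$ on every $(j+1)$-face vanishes. Apply the compactness fact to triples $(c,c',a)$ with $c'$ a cube, taking
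$$H=\operatorname{def}(c)+\sum_v\operatorname{dist}(c_v,c'_v+a_v).$$
It follows that $\partial_{j+1}\psi$ is small in local mean square on $B$.

The group $A_j$ is a finite product of closed subgroups of $\mathbb T$. Apply Proposition 9 to each component in turn, shrinking $B$ each time. This gives $Q$ of degree at most $j$ close to $\psi$. Take $P=P_0+Q$. ∎

Let $\mathcal N$ be the σ-algebra generated by $\mathcal S$ and all polynomial maps to finite-rank $d$-step nilspaces. For each such nilspace $X$, each continuous $F$ on $X$ and each $\varepsilon>0$, there is $C_1$ such that
$$\big|\mathbb E[u\,F(\phi)\mid\mathcal S]\big|\le\varepsilon+C_1\mathsf M[\operatorname{def}\phi]\tag{8}$$
for all $\phi:\Omega\to X$ and all 1-bounded $u\perp L^2(\mathcal N)$.

Indeed, $\mathbb E[uF(P)\mid\mathcal S]=0$ for every polynomial map $P$. By Proposition 10, for small enough $\eta$ the left side of (8) cannot exceed $\varepsilon$ on a set of positive measure where $\mathsf M[\operatorname{def}\phi]\le\eta$. Take $C_1=\|F\|_\infty/\eta$.

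## 7. Dual functions

Given 1-bounded $f_v$ for $\emptyset\ne v\subseteq[d+1]$, their *dual function* is the 1-bounded $g$ defined by
$$\mathbb E[ug]=\Lambda\Big[u(x)\prod_{v\ne\emptyset}f_v(x^v)\Big].$$
It exists because the right side is bounded by $\|u\|_1$. Let $g^{R,y}(x)$ be the value of $g$ after the coordinates of $x$ in $R$ are overwritten by those of $y$.

**Proposition 11.** *Let $g$ be a dual function and $\varepsilon>0$. For all sufficiently small $t$, if $R$ is $t$-random and $y$ is a random point, then*
$$\|g^{R,y}-\mathbb E[g^{R,y}\mid\mathcal N]\|_2^2$$
*is bounded by a measurable function of $R,y$ and auxiliary randomness whose mean is at most $2\varepsilon$.*

The idea is to use the coordinates in $R$ as a reference frame. Varying them attaches to each point $x$ enough data to locate it in a nilspace.

*Proof.* **Step 1: a mixture of cubic couplings.** Let $\mathbf f=(g,(f_v)_v)$. Lemma 8 gives a process $(Y_v)$, indexed by finite sets of nonzero integers, whose finite-dimensional laws are the limits of those of $(\mathbf f(x^v))_v$. It satisfies (N3)(a), because merging blocks just adds their rates.

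As in the treatment of cubic exchangeability in [8], we split the indices. Let $N$ be the negative integers. For finite sets $v$ of positive integers, put
$$W_v=(Y_{v\cup\omega})_{\omega\subset N\text{ finite}}.$$
These take values in a compact metric space $K$. Let $\hat g:K\to\mathbb C$ read the $g$-component at $\omega=\emptyset$.

Let $\mathcal F_J$ be generated by the $Y_v$ with $v\subseteq J$. Let $\tau_j$ be the measure-preserving reflection $Y_v\mapsto Y_{v\triangle\{j\}}$. For $U,U'\in L^2(\mathcal F_J)$ and distinct $i,j\notin J$, property (a) gives
$$\langle U,\tau_iU'\rangle=\langle U,\tau_jU'\rangle=\langle\tau_iU,\tau_jU'\rangle.\tag{9}$$

Consequently, averages of $\tau_jU$ over large finite sets of indices converge in $L^2$ to a limit $\Pi U$ independent of those sets. This holds first for finite $J$, and then for all $U$ by density. The operator $\Pi$ is self-adjoint and Markov, and it is idempotent by (9). For infinite $J$ it preserves $L^2(\mathcal F_J)$, and (9) gives
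$$\mathbb E[\tau_jU\mid\mathcal F_J]=\Pi U\qquad(U\in L^2(\mathcal F_J),\ j\notin J).\tag{10}$$

For infinite $J$, distinct $i,j\notin J$ and bounded $\mathcal F_J$-measurable $U,U'$, we get
$$\mathbb E[U\tau_jU'\mid\mathcal F_{J\cup\{i\}}]=U\,\Pi U'.$$
Thus $\mathcal F_{J\cup\{i\}}$ and $\mathcal F_{J\cup\{j\}}$ are conditionally independent given $\mathcal F_J$. This proves (c) for $W$.

On $L^2(\mathcal F_N)$, the operator $\Pi$ is conditional expectation onto a σ-algebra $\mathcal I$. By (10), $\mathcal I$-measurable functions are fixed by every $\tau_j$ with $j>0$. Each is therefore the same function of every $W_v$. So (a) and (c) survive conditioning on $\mathcal I$. Property (b) also holds conditionally, since
$$\mathbb E[U\tau_1U'\mid\mathcal I]=\Pi U\cdot\Pi U'$$
for bounded $\mathcal F_N$-measurable $U,U'$. Countably many test functions suffice throughout. Hence the conditional law $\theta$ of $W$ given $\mathcal I$ is almost surely a cubic coupling.

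**Step 2: $\hat g$ factors through the nilspace.** Write $Y_v^{(v)}$ for the $f_v$-component of $Y_v$. We claim
$$\hat g(W_\emptyset)=\mathbb E\Big[\prod_{\emptyset\ne v\subseteq[d+1]}Y_v^{(v)}\ \Big|\ W_\emptyset\Big].\tag{11}$$

Test against a continuous function $U$ of finitely many entries of $W_\emptyset$. Realize the negative directions by blocks of rate $t$ and the positive directions by blocks of rate $s$. Fix $x$ and average over $y$. By (T3), as $s\to0$ we may replace $U$ by $\mathbb E[U\mid x]$. By the definition of $g$, the average of $U\prod_vf_v(x^v)$ then tends to that of $Ug(x)$. Letting $t\to0$ proves (11).

Since $\mathcal I\subseteq\sigma(W_\emptyset)$, identity (11) holds under almost every $\theta$. By (N3), $\hat g$ is then measurable with respect to the $d$-step nilspace factor of $\theta$.

By (N2), for every $\varepsilon'>0$ we can therefore choose a finite-rank $X$, a Borel map $\gamma:K\to X$ and a continuous $F$ such that $(\gamma(W_v))_v$ is $\theta$-almost surely a cube and
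$$\mathbb E_\theta|\hat g-F\circ\gamma|<\varepsilon'.$$

**Step 3: removing the dependence on $\theta$.** For $\mathbf w:\Omega\to K$, abbreviate $H((\mathbf w(x^v))_v)$ to $H(\mathbf w)$. Call a continuous $H\ge0$ on $K^{2^{d+1}}$ a *majorant* if
$$|\mathbb E[u\,\hat g(\mathbf w)\mid\mathcal S]|\le\mathsf M[H(\mathbf w)]$$
for all measurable $\mathbf w$ and all 1-bounded $u\perp L^2(\mathcal N)$. The constant $1$ is a majorant.

Fix $\theta,X,F,\gamma$ as in Step 2. For any map $\phi:K\to X$, put
$$H_0=\varepsilon'+|\hat g-F\circ\phi|(W_\emptyset)+C_1\operatorname{def}\big((\phi(W_v))_v\big).$$
Applying $\phi$ to representatives of $\mathbf w$ and using (8), we see that every continuous $H\ge H_0$ is a majorant.

By Lusin's theorem, $\gamma$ is continuous on a compact set $K_0$ of $\theta$-measure arbitrarily near 1. Define $\phi$ by evaluating $\gamma$ at a nearest point of $K_0$. Then $H_0$ is bounded independently of $K_0$, and is continuous at each point of $K_0^{2^{d+1}}$. For large $K_0$, its upper semicontinuous envelope has $\theta$-mean below $3\varepsilon'$. Some continuous $H\geq H_0$ therefore does too. Thus, for almost every $\theta$, the infimum of $\mathbb E_\theta H$ over majorants is zero.

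The set of majorants is separable in the uniform norm. By dominated convergence, there are majorants $H_1,\dots,H_r$ with $\mathbb E\min_i\mathbb E_\theta H_i<\varepsilon$. The least minimizing index is $\mathcal I$-measurable, so it is the same function of $W_\emptyset$ and of $W_{\{1\}}$.

Approximate its indicators in $L^1$ by a continuous partition of unity $b_1,\dots,b_r$ on $K$. For a sufficiently good approximation,
$$H=\sum_i\Big(b_i(W_\emptyset)H_i+\|H_i\|_\infty\,|b_i(W_\emptyset)-b_i(W_{\{1\}})|\Big)$$
has $\mathbb EH<\varepsilon$. By (7), every $\mathbf w$ and $u$ as above satisfy
$$|\mathbb E[u\,\hat g(\mathbf w)]|\le\sum_i\mathbb E\Big[\mathbb E[b_i(\mathbf w)\mid\mathcal S]\,\mathsf M[H_i(\mathbf w)]\Big]\le\Lambda[H(\mathbf w)].\tag{12}$$
After increasing $H$ slightly, we may assume that it depends only on entries with $\omega\subseteq\{-1,\dots,-m\}$, for some $m\ge1$.

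**Step 4: returning to $\Omega$.** Split $R$ uniformly into blocks $R_{-1},\dots,R_{-m}$, and sample another point $y'$. Define $\mathbf w(x)_\omega$ by evaluating $\mathbf f$ at the point that equals $x$ outside $R$, equals $y'$ on the blocks indexed by $\omega$, and equals $y$ on the other blocks. Fill the unused entries with constants.

Then $\hat g(\mathbf w)=g^{R,y}$. In (12), take $u$ to be half the conjugate of $g^{R,y}-\mathbb E[g^{R,y}\mid\mathcal N]$. This bounds the squared norm in the proposition by $2\Lambda[H(\mathbf w)]$.

If $(x^v)$ is an independent cube of rate $s$, the array $(\mathbf w(x^v)_\omega)_{v,\omega}$ is distributed as $\mathbf f$ on a single random cube. Its negative directions have rate $t/m$, and its positive directions have rate $(1-t)s$. By dominated convergence and Lemma 8, the mean of $\Lambda[H(\mathbf w)]$ tends to $\mathbb EH<\varepsilon$ as $t\to0$. ∎

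## 8. Completion of the proof, and sharpness

**Proof of Theorem 4.** By (N2), we can enumerate pairs $(X,F)$, where $X$ ranges over finite-rank $d$-step nilspaces and $F$ over a countable dense set of continuous 1-bounded functions on $X$.

Suppose the theorem fails. For each $j$ there is then a 1-bounded $f_j$ with $\square_t^{d+1}(f_j)\ge\varepsilon$ and
$$\|(f_j\,\overline{F\circ P})^{\le j}\|_2\le1/j$$
for the first $j$ pairs and all polynomial maps $P$. Pass to a subsequence with a fixed alphabet, and let $f$ be the ultralimit.

For every $(X,F)$ and $P$, we have $\mathbb E[f\,\overline{F\circ P}\mid\mathcal S]=0$. The functions $F\circ P$ are closed under products and conjugation, so $f\perp L^2(\mathcal N)$.

By monotonicity, $\Lambda[\prod_v\mathcal C^{|v|}f(x^v)]\ge\varepsilon$. Viewed as a linear form in the function at one vertex, a nonzero expression of this kind is integration against a nonzero dual function $g$. Replacing the function at that vertex by the dual function $\bar g$ keeps the expression nonzero. Doing this at each $v\ne\emptyset$ gives dual functions $g_v$ with
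$$\Lambda\Big[f(x)\prod_{v\ne\emptyset}g_v(x^v)\Big]\ne0.\tag{13}$$

Now fix the blocks and $y$. Since $f\perp L^2(\mathcal N)$,
$$\Big|\mathbb E_x\,f(x)\prod_{v\ne\emptyset}g_v^{I_v,y}(x)\Big|\le\sum_{v\ne\emptyset}\big\|g_v^{I_v,y}-\mathbb E[g_v^{I_v,y}\mid\mathcal N]\big\|_2.$$
By Proposition 11, the mean of the left side tends to zero with the rates. This contradicts (13), and proves Theorems 4 and 1. ∎

**Proposition 12 (converse).** *If a 1-bounded $f$ satisfies (2) with a nilmanifold of degree $d$, then $\square_t^{d+1}(f)\ge\varepsilon$ for some $t,\varepsilon>0$ depending only on $\delta$, $D$ and $(G/\Gamma,F)$.*

*Proof.* Put $\chi=F\circ P$ and $w=T_{1/2}(f\bar\chi)$. Then $|w|\le1$ and $\langle f\bar\chi,w\rangle\ge\delta':=2^{-D}\delta^2$. For a cube of rate $t$, the Efron–Stein decomposition gives $\mathbb E|w(x)-w(x^{\{1\}})|^2\le t$. For small $t$, therefore,
$$\big|\mathbb E\,f(x)\,\overline{\chi(x)\,w(x^{\{1\}})}\big|\ge\delta'/2.$$

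One vertex of a $(d+1)$-cube in $G/\Gamma$ is a continuous function of the others. By Stone–Weierstrass, $\chi(x)$ is uniformly within $\delta'/4$ of a bounded sum of products of bounded functions of the individual $x^v$, $v\ne\emptyset$. The Gowers–Cauchy–Schwarz inequality finishes the proof. ∎

The average $\square_t^{d+1}$ is itself a pairwise-connected correlation. So, over all arities, (2) characterizes exactly the functions that take part in such correlations.

Finally, the degree $k-2$ cannot be lowered. Let $k\ge3$, and let $\mu$ be uniform on $k$-term progressions in $\mathbb F_p$, where $p\ge k$ is prime. Let $Q$ be a sum of $r$ disjoint multilinear monomials of degree $k-2$. The functions
$$f_l=\exp\Big(2\pi i\,(-1)^{l}\tbinom{k-1}{l-1}Q/p\Big)$$
have correlation 1. For each fixed $t>0$, however, $\square_t^{k-2}(f_1)$ is the $r$th power of a number less than 1. Proposition 12 thus rules out (2) with degree $k-3$ as $r\to\infty$.

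## References

1. A. Bhangale, S. Khot, D. Minzer, *On approximability of satisfiable k-CSPs: II*, STOC 2023.
2. A. Bhangale, S. Khot, D. Minzer, *On approximability of satisfiable k-CSPs: IV*, arXiv:2307.16248.
3. A. Bhangale, S. Khot, Y. P. Liu, D. Minzer, *On approximability of satisfiable k-CSPs: VI*, arXiv:2411.15133.
4. A. Bhangale, S. Khot, Y. P. Liu, D. Minzer, *On approximability of satisfiable k-CSPs: VII*, arXiv:2411.15136.
5. M. Braverman, D. Minzer, *Parallel repetition for k-player XOR games*, arXiv:2610.30455.
6. O. Antolín Camarena, B. Szegedy, *Nilspaces, nilmanifolds and their morphisms*, 2010.
7. P. Candela, *Notes on nilspaces: algebraic aspects* and *Notes on compact nilspaces*, Discrete Analysis, 2017.
8. P. Candela, B. Szegedy, *Nilspace factors for general uniformity seminorms, cubic exchangeability and limits*, arXiv:1803.08758.
9. P. Candela, D. González-Sánchez, B. Szegedy, *An inverse theorem for all finite abelian groups via nilmanifolds*, arXiv:2512.17468.
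10. I. Dinur, Y. Filmus, P. Harsha, *Agreement tests on graphs and hypergraphs*, 2017.
11. D. Minzer, *The lens of Abelian embeddings*, arXiv:2602.22183.
12. E. Mossel, *Gaussian bounds for noise correlation of functions*, GAFA 19 (2010).
13. R. O'Donnell, *Analysis of Boolean Functions*, Cambridge University Press, 2014.
14. H. Witsenhausen, *On sequences of pairs of dependent random variables*, SIAM J. Appl. Math. 28 (1975).
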